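\documentclass[12pt]{amsart}
\usepackage{times}
\usepackage{amsfonts}
\usepackage{amsthm}
\usepackage{amsmath}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Hy}{\mathbb H^3}
\newcommand{\KK}{\mathbb K}
\newcommand{\cN}{\mathcal N}
\newcommand{\vv}{\mathfrak v}

\begin{document}

\title{Strongly $1$-bounded factors and hyperbolic volume}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract} Let $Y$ be a closed hyperbolic $3$-manifold which fibers over the circle and let $Y_n$ be its $n$-fold cyclic cover. We show that the $1$-bounded entropy of the group factor of $Y_n$ satisfies
\[ h(L(\pi_1Y_n))=\frac{\vol(Y_n)}{6\pi}+o(n). \]
Thus the isomorphism class of the factor determines the volume of a large cyclic cover up to a ratio tending to $1$. Every closed hyperbolic $3$-manifold has a cofinal tower of finite covers in which the entropy per unit volume tends to $1/6\pi$. The main step is a closing lemma. It turns any long orbit segment of the monodromy on the microstates of the fiber into a microstate for the $3$-manifold group.
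\end{abstract}
\maketitle

\section*{introduction}

The microstates of a finite tuple in a tracial von Neumann algebra are the tuples of $k\times k$ matrices with nearly the same moments. At scale $\epsilon$ they can be covered by about $\exp(k^2\KK_\epsilon)$ balls, and Voiculescu's free entropy dimension $\delta_0$ is the growth rate of $\KK_\epsilon$ against $|\log\epsilon|$. In [11] Jung considered tuples for which $\KK_\epsilon\le|\log\epsilon|+K$. These are the counterparts of sets of finite length in geometric measure theory. He proved that if one entry has finite free entropy, then this condition passes to all other generators, and he called the algebra strongly $1$-bounded. Hayes [8] extracted from the proof a numerical invariant, the $1$-bounded entropy $h(M)$, which is less than $\infty$ exactly for these algebras.

The hope behind [11] was that microstates would attach to a factor a number which recovers the geometry it came from. For dimension this has failed, since the free group factors are isomorphic [16]. What survives is the distinction made in [11]. By [19] and [20], an infinite finitely presented sofic group has a strongly $1$-bounded algebra if and only if its first $L^2$-Betti number vanishes. So it remains to ask what the length itself measures. Hayes, Jekel and Kunnawalkam Elayavalli [9] proved that $h(M^t)=t^{-2}h(M)$, and pointed out that no algebra with $0<h(M)<\infty$ was known.

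We show that it measures hyperbolic volume. Let $Y$ be a closed oriented hyperbolic $3$-manifold fibering over the circle, with cyclic covers $Y_n$. Theorem 5.1 says that
\[ \lim_{n\to\infty}\frac{h(L(\pi_1Y_n))}{\vol(Y_n)}=\frac1{6\pi}. \]
The constant is that of $L^2$-torsion, and is the one in the conjecture of Bergeron and Venkatesh [2] on torsion in homology. It follows that an isomorphism between the factors of two large cyclic covers, of the same or of different manifolds, forces their volumes to be nearly equal. The result is asymptotic. We expect that $h(L(\pi_1Y))=\vol(Y)/6\pi$ for every closed hyperbolic $3$-manifold, but we do not prove this.

The proof follows a pattern from smooth dynamics. The monodromy acts on the microstates of the fiber group, and microstates for $\pi_1Y_n$ are its points of period $n$ modulo conjugation. Orbit segments are counted by the positive Lyapunov exponents, as in the theorems of Ruelle and Pesin [17, 18], and here the exponents add up to $\vol(Y)/6\pi$. For this part we use the iterated covering method of [12], [19] and [9]. The difficulty is to close up the segments. For Axiom A maps this is Bowen's specification theorem [4], which rests on uniform hyperbolicity. That is unavailable here, because $0$ lies in the spectrum of the Laplacian on coexact $1$-forms of $\Hy$. Moreover, closing a segment up to a small error is not enough, since $h$ only sees microstates of arbitrarily good accuracy.

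We use the spectrum at $0$ instead of avoiding it. An almost flat connection on $\Hy$ can be driven by a free Brownian motion along almost closed $1$-forms, in such a way that the It\^o correction cancels its curvature. Free Brownian motion along $\ell^2$-cocycles was used in [6] and [20]. Our groups have only approximately inner such cocycles, and the use of a quadratic term to remove an error goes back to Nash [15]. We then use the complementary series of $SO(3,1)$, the homotopy behind Kasparov's work [13], to split off a small trivial summand from any flat bundle. Repeating this lets an orbit segment die out at both ends. Its two tails can then be wound around the circle at a negligible cost in matrix size.

After fixing notation, we compute the relevant determinant in the first section. The second counts orbit segments and gives the upper bound for $h$. The third shows how to flatten connections, and the fourth contains the closing lemma. The main theorem and its consequences are in the fifth.

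\section*{notation}

All microstates are for tuples of unitaries and consist of $k\times k$ unitaries. The norms $|\cdot|_2$ and $\|\cdot\|_1$ are taken with respect to the normalized trace, and $\|\cdot\|$ is the operator norm. For a tuple $x$ let $K_\epsilon(\Gamma(x;m,k,\gamma))$ be the least number of sets of diameter at most $\epsilon$ which cover the microstate space, and put
\[ \KK_\epsilon(x)=\inf_{m,\gamma}\ \limsup_{k\to\infty}k^{-2}\log K_\epsilon(\Gamma(x;m,k,\gamma)). \]
Then $\delta_0(x)=\limsup_{\epsilon\to0}\KK_\epsilon(x)/|\log\epsilon|$ by [10]. If $x$ generates $M$, then $h(M)$ is the supremum over $\epsilon$ of the same quantity for coverings modulo unitary conjugation [8, 9]. A \emph{good} microstate is one for which $m,k,\gamma^{-1}$ are large in terms of all the other parameters. A subdivision of a set into at most $\exp(k^2(c+o(1)))$ pieces is said to have \emph{cost} $c$.

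We write $\tau$ for traces, $\Tr$ for the unnormalized trace on matrices over a group factor, and $\Delta=\exp\Tr\log|\cdot|$ for the Fuglede--Kadison determinant. The letter $C$ and the constants in $O(\cdot)$ depend at most on the fibered manifold $Y$ unless a subscript says otherwise.

\section{Mapping tori and determinants}

Write $G=\pi_1Y=\Pi\rtimes\langle\sigma\rangle$, where $\Pi$ is the group of the fiber, and set
\[ G_n=\pi_1Y_n=\Pi\rtimes\langle\sigma^n\rangle,\qquad \vv=\frac{\vol(Y)}{6\pi}. \]
These groups are icc and residually finite. Let $a=(a_1,\dots,a_d)$ be the standard generators of $\Pi$, with relator $R$, and put $\beta=d-1$. By [5], or [20, Theorem C], $\delta_0(a)=\beta$. Put
\[ a^{(j)}=\sigma^ja\sigma^{-j},\qquad a^{[n]}=(a^{(0)},\dots,a^{(n-1)}). \]
Choose a $d$-tuple of words $w$ with $a^{(1)}=w(a)$. By Nielsen's theorem we may assume that $R\circ w$ is conjugate to $R^{\pm1}$ in the free group. We have $a^{(j+1)}=w(a^{(j)})$ for all $j$.

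Let $J\in M_d(\mathbb Z\Pi)$ be the matrix of Fox derivatives of $w$, let $\nabla$ be the row of Fox derivatives of $R$, and put $T=\sigma^{-1}J$. By the chain rule the $m$-th iterate of $w$ has Fox matrix $J_m=\sigma^mT^m$, and $\nabla T=\pm\sigma^{-1}u\nabla$ for some $u\in\Pi$. The operator $\nabla\nabla^*$ is the Laplacian of the graph dual to the tiling of the universal cover of the fiber. It is invertible because $\Pi$ is not amenable. So the projection $P\in M_d(L(\Pi))$ onto $\ker\nabla$ has trace $\beta$, and $TP=PTP$.

Let $\phi(\lambda)$ be the trace of the spectral projection of $|1-T|$ for $[0,\lambda]$.

\begin{lemma} We have $\int_0^1\phi(\lambda)\,d\lambda/\lambda<\infty$, and
\[ \lim_{m\to\infty}\frac1m\Tr\log(1+|T^m|)=\lim_{m\to\infty}\frac1m\Tr\log(1+|T^mP|)=\vv. \]
\end{lemma}

\begin{proof} The cellular $L^2$-complex of $Y$ is the mapping cone of three maps. One is $1-T$. The other two have the form $1\pm g$ with $g\in G$ of infinite order, and have determinant $1$. By the formula for the $L^2$-torsion of a mapping torus [14, Theorem 7.29], $1-T$ is injective, of determinant class, and $\log\Delta(1-T)=-\rho^{(2)}(\widetilde Y)$. This gives the first assertion. By [14, Theorem 4.3], $-\rho^{(2)}(\widetilde Y)=\vv$. The corner $(1-P)(1-T)(1-P)$ is similar, through $\nabla$, to $1\mp\sigma^{-1}u$. Hence the determinant of $P-TP$, taken in the corner by $P$, is also $e^{\vv}$.

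For $|\zeta|=1$ there is an automorphism of $L(G)$ fixing $L(\Pi)$ with $\sigma^{-1}\mapsto\zeta\sigma^{-1}$. Thus $\zeta T$ has the same distribution as $T$, and $\zeta TP$ the same as $TP$. Let $\mu$ be the unnormalized Brown measure of $T$ or of $TP$. Averaging the determinant over $\zeta$ gives $\int\log^+|z|\,d\mu=\vv$. Finally, Haagerup and Schultz [7, Theorem 8.1] proved that for any $x$ in a $\mathrm{II}_1$-factor, $|x^m|^{1/m}$ converges strongly to an operator distributed as $|z|$ under the Brown measure of $x$. The two limits follow.
\end{proof}

\section{Microstates of orbit segments}

A microstate for $a^{[n]}$ is written $\xi=(\xi^{(0)},\dots,\xi^{(n-1)})$. We use the mean square and the maximum over $j$ of the distances between the $\xi^{(j)}$, and denote the resulting quantities by $\KK_\epsilon(n)\le\KK^{\max}_\epsilon(n)$. The second is subadditive in $n$, so
\[ e(\epsilon)=\lim_{n\to\infty}\frac1n\KK^{\max}_\epsilon(n) \]
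exists. Fix a sequence of microstates $u_k$ for $\sigma^n$. As in [11], let $\Xi_n$ consist of those $\xi$ for which $(\xi,u_k)$ is a microstate for $(a^{[n]},\sigma^n)$, with the mean square metric. The last entry of any good microstate for this generating tuple of $L(G_n)$ is nearly conjugate to $u_k$. Hence
\begin{equation} h(L(G_n))\le\sup_{\rho>0}\KK_\rho(\Xi_n). \end{equation}

We will linearize relations. Given tuples of unitaries $\xi,\xi'$, write $\xi'=e^\alpha\xi$ entrywise, with $\alpha$ skew-adjoint, $\|\alpha\|\le\pi$ and $|\xi'-\xi|_2\le|\alpha|_2\le2|\xi'-\xi|_2$. For a word $W$ of length $\ell$, Taylor's formula gives
\begin{equation} \|W(\xi')W(\xi)^*-1-\partial W(\xi)\alpha\|_1\le C\ell^2|\alpha|_2^2. \end{equation}
Here $\partial W(\xi)$ is the Fox derivative, with words in $\xi$ acting by conjugation. If $\xi$ is a good microstate for a tuple of group elements, then so is $\xi\otimes\bar\xi$. So the singular values of such operators on skew-adjoint matrices, counted with weight $k^{-2}$, are distributed nearly as for the corresponding matrix over the group ring. Two elementary facts are used repeatedly.

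\begin{itemize}
\item[(E1)] An ellipsoid with semi-axes $s_i$ is covered by $\prod_iC(1+s_i/\rho)$ sets of diameter $\rho$. This is the usual comparison of volumes.
\item[(E2)] Let $L\ge1>\theta>0$, and consider the $p$-tuples $b$ with $\|b_i\|\le L$ and $\sum\|b_i\|_1\le s$. They can be divided, at cost $C(s/\theta)\log(CL/\theta)$, into sets of $|\cdot|_2$-diameter at most $C(\sqrt{s\theta}+\theta^2\sqrt p)$. Indeed, the singular values below $\theta$ contribute at most $\sqrt{s\theta}$ to $|b|_2$. What remains has total rank at most $sk/\theta$, and we take a $\theta^2$-net of such tuples in operator norm.
\end{itemize}

\begin{lemma} There is a function $\eta(\epsilon)$, tending to $0$ with $\epsilon$, such that for all $n$, all small $\epsilon$ and $0<\rho<\epsilon$,
\begin{align*}
\KK_\rho(\Xi_n)&\le\KK_\epsilon(n)+n\eta(\epsilon),\\
\KK_\rho(n)&\le\KK_\epsilon(n)+n\eta(\epsilon)+\beta|\log\rho|+C\log|\log\rho|.
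\end{align*}
\end{lemma}

\begin{proof} In the first case consider the relations $\xi^{(j+1)}=w(\xi^{(j)})$ for $0\le j<n$, where $\xi^{(n)}=u_k\xi^{(0)}u_k^*$. In the second take these for $j<n-1$, together with $R(\xi^{(j)})=1$ for all $j$. Let $\mathcal D$ be the linearization of the relations.

We first bound the small spectrum of $\mathcal D$ over the group ring. Substitute $b_j=\sigma^{-j}\alpha^{(j)}$. In the first case $\mathcal D$ becomes
\[ \mathcal D_0b=(b_{j+1}-Tb_j)_{j\in\mathbb Z/n}. \]
This is a direct sum of $n$ operators with the singular values of $1-T$. So its spectral subspace for $[0,\lambda]$ has dimension $n\phi(\lambda)$. In the second case $\mathcal D$ becomes $((b_{j+1}-Tb_j)_{j<n-1},(\nabla b_j)_j)$. On its spectral subspace for $[0,\lambda]$ we have $\|(1-P)b\|\le C\lambda\|b\|$, so $b\mapsto Pb$ is injective there when $\lambda$ is small. The condition $Pb_0=TPb_{n-1}$ has codimension at most $\beta$, and when it holds $\|\mathcal D_0Pb\|\le C\lambda\|Pb\|$. The dimension is therefore at most $\beta+n\phi(C\lambda)$.

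Now take a set of good microstates of diameter $s$, fix $\xi$ in it, and write the others as $e^\alpha\xi$. By (2), the entries of $\mathcal D\alpha$ have norm at most $C$, and their trace norms add up to at most $Cns^2$. By (E2), at cost $Cns|\log s|$ we may assume that $\mathcal D\alpha$ varies by at most $Cs^{3/2}$ in mean square. The component of $\alpha$ in the singular directions above $s^{1/4}$ then varies by at most $Cs^{5/4}$. We cover the other component by (E1). This divides our set into sets of diameter $s^{6/5}$, at total cost
\[ \big(\beta+n\phi(Cs^{1/4})\big)\log(Cs^{-1/5})+Cns|\log s|. \]
The term $\beta$ is absent in the first case.

Apply this along a sequence $s_{i+1}=s_i^{6/5}$ which starts in $[\epsilon,\epsilon^{5/6}]$ and ends at $\rho$. There are at most $C\log|\log\rho|$ steps. Since $\phi$ is increasing,
\[ \sum_i\phi(Cs_i^{1/4})|\log s_i|\le C\int_0^{\epsilon^{1/6}}\phi(\lambda)\frac{d\lambda}\lambda. \]
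This tends to $0$ by Lemma 1.1, and so does $\sum s_i|\log s_i|$.
\end{proof}

\begin{lemma} For small $\epsilon$, $\ \vv-\eta(\epsilon)\le e(\epsilon)\le\vv$. \end{lemma}

\begin{proof} Fix $m$ and let $\rho$ be small in terms of $m$ and $\epsilon$. Suppose $\xi^{(j)}$ is confined to a set of diameter $\rho$. By (2) and (E2), at cost $C_m\rho|\log\rho|$ we confine $\xi^{(j+m)}$ to within $C_m\rho^{3/2}$ of a translate of the image of a ball of radius $2\rho$ under the linearization of the $m$-th iterate of $w$. By (E1) we then confine it to a set of diameter $\rho$, at cost $\Tr\log(1+|T^m|)+C$. The intermediate $\xi^{(i)}$ vary by at most $C_m\rho<\epsilon$. Proceeding along $j=0,m,2m,\dots$ we obtain
\[ e(\epsilon)\le\frac1m\big(\Tr\log(1+|T^m|)+C+C_m\rho|\log\rho|\big). \]
Let $\rho\to0$ and then $m\to\infty$. Lemma 1.1 gives the upper bound.

For the lower bound choose $b\ge1$ so that $e^{bm}$ exceeds $\|T^m\|$ and the lengths of the words in the $m$-th iterate of $w$, for all $m\ge1$. For large $n$ put
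\[ \rho=e^{-12bn},\qquad\rho'=e^{-bn}\rho. \]
Take a set of good microstates for $a^{[n]}$ of mean square diameter $\rho$. We estimate the cost of confining $\xi^{(0)}$ to a set of diameter $\rho'$.

Both $\xi^{(0)}$ and $\xi^{(n-1)}$ vary by at most $\sqrt n\rho$. Linearize $R$ and the $(n-1)$-st iterate of $w$ at one point of the set. The errors in (2) have trace norm at most $\rho^{3/2}$ and operator norm at most $Ce^{bn}$. Apply (E2) with $\theta=\rho$. At a cost which tends to $0$ with $n$, we may assume that the difference $\delta$ of any two of the tuples $\alpha^{(0)}$ satisfies
\[ |\delta|_2+|J_{n-1}\delta|_2\le C\sqrt n\rho,\qquad|\nabla\delta|_2\le C\rho^{5/4}. \]
So $\delta$ lies in the ellipsoid $\langle Q\delta,\delta\rangle\le Cn\rho^2$, where $Q=1+J_{n-1}^*J_{n-1}+\rho^{-1/2}\nabla^*\nabla$. Over the group ring,
\[ J_{n-1}^*J_{n-1}\ge\tfrac12|J_{n-1}P|^2-e^{2bn}(1-P),\qquad\nabla^*\nabla\ge C^{-1}(1-P). \]
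Hence $Q\ge\frac12(P+|T^{n-1}P|^2)+e^{2bn}(1-P)$. By (E1) and Lemma 1.1 the cost is at most
\begin{align*}
\Tr\log\big(C+C\sqrt n\,e^{bn}Q^{-1/2}\big)&\le\beta bn-\Tr\log(1+|T^{n-1}P|)+O(\log n)\\
&=\beta bn-n\vv+o(n).
\end{align*}
Every good microstate for $a$ extends to one for $a^{[n]}$. With Lemma 2.1 we get
\[ \KK_{\rho'}(a)\le\KK_\epsilon(n)+n\eta(\epsilon)+\beta|\log\rho'|-n\vv+o(n). \]
Since $\delta_0(a)=\beta$ and $\KK_\rho(a)$ is monotone in $\rho$, the left side is $\beta|\log\rho'|+o(n)$ along a subsequence of $n$. Thus $e(\epsilon)\ge\vv-\eta(\epsilon)$.
\end{proof}

From (1) and the two lemmas we have:

\begin{corollary} Each $h(L(G_n))$ is finite, and $\limsup_n h(L(G_n))/n\le\vv$. \end{corollary}

\section{Flattening almost flat connections}

We identify $\widetilde Y$ with $\Hy$. In this section and the next, $\cN$ is a $\mathrm{II}_1$-factor with an action of $G_n$, and $\Lambda$ is either $\Pi$ or $G_n$.

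A \emph{$\Lambda$-bundle} is a bundle $E$ of Hilbert $\cN$-modules over $\Hy$, smooth for the operator norm, on which $\Lambda$ acts by unitary maps semilinear for the action on $\cN$. Its fibers are isomorphic to $q\cN^m$ for a projection $q\in M_m(\cN)$, and its \emph{rank} is $\Tr q$. We give $\End(E_x)$ its normalized trace $\tau$. All connections are unitary and $\Lambda$-invariant, and are smooth unless stated otherwise. The norm of a differential form is the supremum of the operator norms of its values on unit vectors. The curvature of $D+Z$ is $F+DZ+Z\wedge Z$, where $F$ is the curvature of $D$.

A \emph{free extension} of $\cN$ is $\cN'=\cN*(*_{g\in G_n}L(\mathbb F_\infty))$, with $G_n$ permuting the new factors. Thus
\[ \cN'\rtimes G_n=(\cN\rtimes G_n)*L(\mathbb F_\infty). \]
Countably many successive free extensions form a free extension, and we carry bundles along by extension of scalars. Let $I$ be a countable free $\Lambda$-set with an equivariant map $j\mapsto z_j\in\Hy$. Over a free extension there are free Brownian motions $S_j$ in $\End(E_{z_j})$, permuted by $\Lambda$, which are free from each other and from the original endomorphism algebra once the fibers are identified by unitaries over $\cN$. To get them, compress matrices of free Brownian motions. The choice of identifications is immaterial, since conjugating the $S_j$ by unitaries of the original algebra does not change the joint distribution. The same applies to circular elements.

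The derivative $d$ has no bounded right inverse on closed $2$-forms of $\Hy$. The next lemma supplies the missing part as a product of two almost closed forms.

\begin{lemma} Let $L\ge2$ and $\eta>0$. There are a free $G$-set $I$ with an equivariant map $j\mapsto z_j\in\Hy$, real $1$-forms $\omega_j$, and operators $\mathcal B,\mathcal C_j$ from $2$-forms to $1$-forms, with the following properties. They are $G$-equivariant and preserve smoothness. The operators have real integrable kernels of finite propagation, and near any point only finitely many $j$ contribute. If $\Phi$ is a smooth $2$-form with values in a $C^*$-algebra and $\|\Phi\|\le1$, then at every point
\[ \sum|\omega_j|^2\le C,\quad\sum|d\omega_j|^2\le\eta^2,\quad\|\mathcal B\Phi\|\le C,\quad\sum\|\mathcal C_j\Phi\|^2\le CL^2. \]
If also $\|d\Phi\|\le L^{-2}$, and $H_j$ is the value of $d\mathcal C_j\Phi$ on a fixed pair of unit vectors, then
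\begin{equation} \Big\|\Phi-d\mathcal B\Phi-\sum\omega_j\wedge\mathcal C_j\Phi\Big\|\le\frac CL,\qquad\Big\|\sum H_jH_j^*\Big\|\le\frac CL. \end{equation}
\end{lemma}

\begin{proof} We begin by smoothing. Let $\square$ be the Hodge Laplacian, and let $f_0$ be an even Schwartz function with $f_0(0)=1$ and compactly supported Fourier transform. Put $S=f_0(\sqrt\square)$ and $Q=d^*\square^{-1}(1-S)$. Both have finite propagation. The kernel of $S$ is smooth, and that of $Q$ is integrable, as $Q$ has order $-1$. We have $dS=Sd$ and $1-S=dQ+Qd$. So $\Psi=S\Phi$ has bounded derivatives of all orders. When $\|d\Phi\|\le L^{-2}$, both $d\Psi$ and $\Phi-dQ\Phi-\Psi$ are $O(L^{-2})$. All error terms below are computed under this assumption. The bounds on $\mathcal B$ and $\mathcal C_j$ will not use it.

For $\xi\in\partial\Hy$ take upper half-space coordinates $(y_1,y_2,t)$ with $\xi=\infty$. With $\alpha,\beta\in\{1,2\}$, write
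\[ \Psi=\sum_\alpha g_\alpha\,dt\wedge dy_\alpha+g_0\,dy_1\wedge dy_2. \]
Then $\partial_1g_2-\partial_2g_1=\partial_tg_0+O(L^{-2}t^{-3})$. Let $\chi$ be smooth, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. Put $s=\log(t'/t)$ and $\chi_L=\chi(s/L)$. With the integrands evaluated at $(y,t')$, define
\begin{align*}
B^\xi&=-\sum_\alpha\Big(\int_t^\infty\chi_Lg_\alpha\,dt'\Big)dy_\alpha,\\
c_\alpha&=-2t\Big(\int_t^\infty\chi_Lg_\alpha\,dt'\Big)dt+\sum_\beta\Big(\int_t^\infty\chi_L(t'^2-t^2)\partial_\beta g_\alpha\,dt'\Big)dy_\beta.
\end{align*}
Let $v$ be the unit vector at $x=(y,t)$ pointing to $\xi$. The pair $(c_1,c_2)/t$ is an intrinsically defined $1$-form $\hat c(x,v)$ with values in $v^\perp$. We have $\|B^\xi\|\le C$ and $\|\hat c\|\le CL$, and differentiation gives $dB^\xi=\Psi+O(1/L)$.

Let $\nu_x$ be the visual probability measure at $x$, regarded also as a measure on the unit vectors $v$. Its density at $\xi$, as a function of $x$, is proportional to $t^2$. So $B=\int B^\xi d\nu_x(\xi)$ satisfies
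\begin{equation} \Psi=dB+I_1+O(1/L),\qquad I_1=-2\int\frac{dt}t\wedge B^\xi\,d\nu_x(\xi). \end{equation}
Transport $\Psi$ from $\exp_x(sv)$ back to $x$ along the geodesic. Split the result into the part coming from $g_0$ and the part coming from $g_1,g_2$. Let $N_0(s)$ and $N_1(s)$ be the averages of these parts over $v$. Then $I_1=2\int_0^\infty\chi_Le^{-s}N_1\,ds$. Also
\[ \int t^{-2}\sum_\alpha dy_\alpha\wedge c_\alpha\,d\nu_x=I_1+I_2. \]
Here $I_1$ comes from the $dt$-terms of the $c_\alpha$. The other terms involve $\partial_2g_1-\partial_1g_2$, and an integration by parts in $t'$ gives
\[ I_2=\int_0^\infty\big(2\chi_L+L^{-1}\chi'(s/L)(1-e^{-2s})\big)N_0\,ds+O(1/L). \]
Apply Stokes' theorem on the ball of radius $s$ about $x$ to $\langle v,X\rangle\Psi$, where $X\in T_x\Hy$ and $v$ is the angular variable. It gives
\[ N_0(s)=\frac1{\sinh^2s}\int_0^sN_1(u)\sinh u\,du+O(L^{-2}). \]
In particular $N_0(s)=O(e^{-s}+L^{-2})$. Since $\sinh u\int_u^\infty\sinh^{-2}s\,ds=e^{-u}$, we obtain $I_2=I_1+O(1/L)$. Thus (4) becomes
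\begin{equation} \Psi=dB+\frac12\int t^{-2}\sum_\alpha dy_\alpha\wedge c_\alpha\,d\nu_x+O(1/L). \end{equation}

Next, $c_\alpha$ would be closed but for the cutoff. Precisely,
\[ dc_\alpha=-\frac1{Lt}\sum_\beta Y_{\alpha\beta}\,dt\wedge dy_\beta,\qquad Y=\int_L^{2L}\chi'(s/L)(1-e^{-2s})\,m(s,v)\,ds, \]
where $m_{\alpha\beta}(s,v)=t'^3\partial_\beta g_\alpha$. For fixed $x$ and $s$, $m$ is a tensor field on the sphere of unit vectors $v$. It is bounded by $C$ and its derivative is bounded by $Ce^s$. The horosphere about $\xi$ and the sphere of radius $s$ about $x$ are tangent at $\exp_x(sv)$, and both are umbilic. So $m$ is the sum of two terms. One is $1/\sinh s$ times the covariant derivative in $v$ of the bounded field $(t'^2g_\alpha)_\alpha$. The other is $\pm(1+\coth s)t'^2g_0$ times the area tensor. Pair $m$ with a $C^1$ tensor field $f$. Integrating the first term by parts, and applying Stokes' theorem on the ball to the second, we get
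\[ \Big\|\int\sum m_{\alpha\beta}f_{\alpha\beta}\,d\nu_x\Big\|\le Ce^{-s}\|f\|_{C^1}+CL^{-2}\|f\|. \]
For $f=m(s',\cdot)^*$ with $s'\le s$ this is at most $Ce^{-(s-s')}+CL^{-2}$. Integration in $s$ and $s'$ gives
\begin{equation} \Big\|\int\sum Y_{\alpha\beta}Y_{\alpha\beta}^*\,d\nu_x\Big\|\le CL. \end{equation}

It remains to replace boundary points by distant interior points. For $z\in\Hy$ let $\vartheta_z(x)\in T_z\Hy$ be the unit vector pointing to $x$, and let $\rho=d(x,z)$. Take $\psi\in C_c^\infty(1,2)$ with $4\pi\int\psi^2=1$, and put $\psi_A=A^{-1/2}\psi(\rho/A)$ for a large $A$. Define $T_z\Hy$-valued forms by
\[ \omega_z=\psi_A\,d\vartheta_z,\qquad\mathcal C_z\Phi=\tfrac12\psi_A\,d\vartheta_z(\hat c(x,v)), \]
where $v$ points from $x$ to $z$. Put $\mathcal B\Phi=Q\Phi+B$. The map $d\vartheta_z$ kills $v$, and is $1/\sinh\rho$ times an isometry on $v^\perp$. Also $dz=4\pi\sinh^2\rho\,d\rho\,d\nu_x$. So $\int\langle\omega_z\wedge\mathcal C_z\Phi\rangle dz$ is exactly the second term of (5). The four bounds preceding (3) hold with integrals in place of sums, since $\int|d\omega_z|^2dz=O(A^{-2})$.

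Fix $x_0=(0,1)$ and let $z\to\xi$ along the vertical ray. Near $x_0$ the field $v$ converges smoothly to the vertical field. The form $\sinh d(x_0,z)\,d\vartheta_z$ converges smoothly to $(dy_1,dy_2,0)$ in a suitable orthonormal frame. The derivatives of $\hat c$ are bounded in terms of $L$. Hence at $x_0$
\[ d\mathcal C_z\Phi=\frac1{2\sinh\rho}\big(\psi_A\,(dc_1,dc_2,0)+o(A^{-1/2})\big)\qquad(A\to\infty), \]
uniformly in $\Phi$, $x_0$ and $z$. By (6), the integral form of the second inequality in (3) holds for large $A$. Finally replace the integrals over $z$ by Riemann sums for a fine $G$-invariant partition of $\Hy$. The index $j$ runs over the cells and the vectors of an equivariant orthonormal frame, and each term carries the square root of the volume of its cell.
\end{proof}

We use the free It\^o calculus of [3], with the rule $dS_j\,y\,dS_l=\delta_{jl}\tau(y)\,ds$ for adapted $y$. We need the following form of their Burkholder--Gundy inequality. Below, $\|\cdot\|_\pi$ is the projective tensor norm, and $(b\otimes c)\#S=bSc$.

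\begin{lemma} Let $Z=\int\sum_jU_j\#dS_j$ be a self-adjoint stochastic integral with finitely many adapted integrands. Then $\|Z\|^2\le8\int k\,ds$ for $k=\sum\|U_j\|_\pi^2$. If $U_j\#dS_j=[H_j,u_j\,dS_j\,u_j^*]$ with $H_j$ skew-adjoint and $u_j$ unitary, the same holds for $k=4\|\sum H_jH_j^*\|$.
\end{lemma}

\begin{proof} In both cases $|\tau(y'\,dZ\,y\,dZ)|\le k\|y\|_1\|y'\|_1\,ds$. This is immediate in the first case. In the second,
\[ dZ\,y\,dZ=\sum\big(2\tau(yH_j)H_j-\tau(y)H_j^2-\tau(yH_j^2)\big)ds, \]
and $\sum|\tau(yH_j)|^2\le\|y\|_1^2\|\sum H_jH_j^*\|$ by the Cauchy--Schwarz inequality. Let $M_p=\tau(Z^{2p})$. It\^o's formula, and Cauchy--Schwarz for the odd powers, give
\[ M_p'\le pk\sum_{i+l=2p-2}\|Z^i\|_1\|Z^l\|_1\le2pk\sum_{i+l=p-1}M_iM_l. \]
By induction $M_p$ is at most the $2p$-th moment of a semicircular element of variance $2\int k\,ds$.
\end{proof}

\begin{theorem} There is $r_0>0$ with the following property. Let $D$ be a connection on a $\Lambda$-bundle whose curvature satisfies $\tau(F)=0$ and $\|F\|\le r\le r_0$. Then over a free extension there is a flat connection $D'$ with
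\[ \|D'-D\|\le Cr^{1/12},\qquad\tau(D'-D)=0. \]
The covariant derivatives of $D'-D$ are bounded in terms of any uniform local bounds on the derivatives of the connection form of $D$.
\end{theorem}

\begin{proof} We first show that the curvature bound can be halved by a traceless change of norm at most $Cr^{1/12}$. Put
\[ s_0=r^{1/6},\qquad\kappa=2/s_0,\qquad L=s_0^{-2},\qquad\eta=r, \]
and take the data of Lemma 3.1. Divide $[0,s_0]$ into steps of a small length $\varsigma$. Suppose that at the start of a step we have a connection, again called $D$, with $\tau(F)=0$ and $\|F\|\le2r$.

Let $U(x,y)$ be parallel transport along the geodesic from $y$ to $x$. Its covariant derivative in either endpoint is an integral of $F$ against a Jacobi field vanishing at the other endpoint. Since $\int_0^\rho\sinh s\,ds\le\sinh\rho$, this derivative has norm at most $Cr$, whatever the distance from $x$ to $y$. Consider the $\End(E_x)$-valued $2$-form $F_x(y)=U(x,y)F(y)U(x,y)^*$. By the Bianchi identity $\|dF_x\|\le Cr^2$, so (3) applies to $F_x/2r$. The covariant derivative of $F_x$ in the subscript also has norm at most $Cr^2$. Define traceless skew-adjoint forms
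\[ b(x)=(\mathcal BF_x)(x),\qquad c_j(x)=(\mathcal C_jF_x)(x). \]
At the point $x$ we then have
\begin{equation} Db=d\mathcal BF_x+O(r^2),\qquad\sum_j\|Dc_j-d\mathcal C_jF_x\|^2\le CL^2r^4. \end{equation}

Put $d\tilde S_j=U(x,z_j)\,dS_j\,U(x,z_j)^*$. Keeping all coefficients frozen during the step, replace $D$ by $D+Z$, where $Z$ starts at $0$ and
\[ dZ=\mathrm i\sum_j\Big(\omega_j\,d\tilde S_j-\frac\kappa2[c_j,d\tilde S_j]\Big)-\kappa b\,ds. \]
The form $Z$ is smooth, skew-adjoint, invariant and traceless, so the curvature stays traceless. Since $\tau(c_j)=0$, the It\^o rule gives $[d\tilde S_j,[c_j,d\tilde S_j]]=-2c_j\,ds$. Therefore
\[ dZ\wedge dZ=-\kappa\sum\omega_j\wedge c_j\,ds+O(\kappa^2L^2r^2)\,ds. \]
By (3) and (7), the drift of the new curvature $F+DZ+Z\wedge Z$ is
\[ -\kappa F+O(\kappa r/L+\kappa^2L^2r^2)+O_r(\varsigma^{1/2}). \]
Its martingale part has two kinds of terms. The first is $-\frac{\mathrm i\kappa}2\sum[d\mathcal C_jF_x,d\tilde S_j]$. By (3), the second case of Lemma 3.2 applies to it with $k^{1/2}\le C\kappa rL^{-1/2}$. The remaining terms come from $d\omega_j$, from the derivatives of $U(x,z_j)$, from the error in (7), and from $Z\wedge dZ+dZ\wedge Z$. The first case of Lemma 3.2 applies to them with
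\[ k^{1/2}\le C(\eta+r+\kappa Lr^2)+O_r(\varsigma^{1/2}). \]

Let $F_l$ be the curvature after $l$ steps. Solve the linear recursion for $F_l$, and apply Lemma 3.2 to the martingale terms summed over all the steps, with their weights $(1-\kappa\varsigma)^i\le1$. This gives
\begin{align*}
\|F_l\|&\le(1-\kappa\varsigma)^lr+C(r/L+\kappa L^2r^2)\\
&\qquad+Cs_0^{1/2}(r+\kappa rL^{-1/2}+\kappa Lr^2)+O_r(\varsigma^{1/2})\\
&\le(1-\kappa\varsigma)^lr+Cr^{13/12}
\end{align*}
when $\varsigma$ is small enough. For small $r_0$ this is at most $2r$, so the construction continues to time $s_0$. At that time it is at most $e^{-2}r+Cr^{13/12}\le r/2$. By Lemma 3.2 the total change of the connection is at most $Cs_0^{1/2}(1+\kappa Lr)+Cr\le Cr^{1/12}$.

Repeat this with $r/2,r/4,\dots$. The connections converge uniformly to a continuous connection $D_\infty$ within $Cr^{1/12}$ of the original $D$. Its holonomy around every loop in $\Hy$ is trivial, so it has a parallel unitary frame $V$. To smooth it, let $\varrho(x,y)$ be a smooth radial probability kernel supported on $d(x,y)\le1$. Put
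\[ \tilde V(x)=\int\varrho(x,y)U(x,y)V(y)\,dy, \]
where $U$ now refers to the original $D$. Both $\tilde V-V$ and $D\tilde V$ are $O(r^{1/12})$. For the latter, use $\int d_x\varrho\,dy=0$ and the bound on the derivative of $U$. All derivatives of $\tilde V$ fall on $\varrho$ and $U$. Let $D'$ be the flat connection for which the unitary part of $\tilde V$ is parallel. It does not depend on the choice of $V$, hence is invariant, and it satisfies the required bounds. The scalar form $\tau(D'-D)$ is closed because both curvatures are traceless. Subtracting it from $D'$ finishes the proof.
\end{proof}

\section{Closing up orbit segments}

If $e\in\cN$ is a $G_n$-invariant projection, write $\underline e$ for the trivial flat bundle $\Hy\times e\cN$. We first deform an arbitrary flat bundle, through almost flat connections, until such a summand appears.

\begin{lemma} For every $\epsilon>0$ there are $\delta\in(0,1)$ and $N\in\mathbb N$ with the following property. Let $(E,D)$ be a flat $\Pi$-bundle and $e\in\cN$ an invariant projection of trace $\delta\cdot\operatorname{rank}E$. Over a free extension there are connections $D=D_0,D_1,\dots,D_N$ on $E$, with curvatures of norm at most $\epsilon$, such that
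\[ \|D_{i+1}-D_i\|\le\epsilon,\qquad\tau(D_i-D)=0,\qquad(E,D_N)\cong E'\oplus\underline e \]
for a flat $\Pi$-bundle $E'$. The covariant derivatives of $D_i-D$ have bounds depending only on $\epsilon$ and their order.
\end{lemma}

\begin{proof} We start with a model. Let $\mathcal H=L^2(S^2)=\bigoplus_{\ell\ge0}\mathcal H_\ell$ carry the quasi-regular unitary representation $\pi$ of $SO_0(3,1)$. It is decomposed into spherical harmonics about a point $o\in\Hy$. For $X\in T_o\Hy$, multiplication by the linear function $\langle X,\cdot\rangle$ has the form $\sum_{\ell\ge1}(T_\ell(X)+T_\ell(X)^*)$, where $T_\ell(X):\mathcal H_{\ell-1}\to\mathcal H_\ell$. The transvection $X$ acts by half the commutator of this operator with the spherical Laplacian. That is, $\pi(X)=\sum\ell\,(T_\ell(X)-T_\ell(X)^*)$. For a large integer $m$ and $0\le s\le1$ put
\[ \chi_\ell=\max\Big(0,1-\frac{\ell-1}m\Big),\qquad\pi_s(X)=\sum_{\ell\ge1}\sqrt{\ell^2-s\chi_\ell}\,\big(T_\ell(X)-T_\ell(X)^*\big). \]
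This is a truncation of the complementary series. Let $A_s$ be the $SO_0(3,1)$-equivariant $1$-form on $\Hy$ whose value at $o$ is $\pi_s-\pi$. Its values are skew-adjoint and traceless, with rank bounded in terms of $m$. Also $A_0=0$, $\|A_s\|\le C$ and $\|A_s-A_{s'}\|\le C|s-s'|^{1/2}$.

The curvature of $d+A_s$ at $o$ is $[\pi_s(X),\pi_s(X')]-[\pi(X),\pi(X')]$. Since multiplication operators commute, it is block diagonal and vanishes on $\mathcal H_0$. On $\mathcal H_\ell$ with $\ell\ge1$ it equals
\[ s(\chi_{\ell+1}-\chi_\ell)\big(T_{\ell+1}(X)^*T_{\ell+1}(X')-T_{\ell+1}(X')^*T_{\ell+1}(X)\big). \]
So its norm is at most $2/m$. For $s=1$ the coefficient of $T_1$ vanishes. Hence the equivariant unit section $x\mapsto1_x$, with $1_o$ the constant function, is parallel for $d+A_1$.

Next we move the model into a multiple of the regular representation. For $x\in\Hy$ and $\xi\in S^2$, use half-space coordinates with $\xi=\infty$ and $x=(y,t)$. Define a unit vector in $L^2(\Hy)$ by
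\[ \mu_{x,\xi}(y',t')=B^{-1/2}\psi_1\big(B^{-1}\log(t'/t)\big)\,\psi_2\big(|y'-y|/t'\big). \]
Here $\psi_1\in C_c^\infty(1,2)$ and $\psi_2$ are suitably normalized bump functions, with $\psi_2$ constant near $0$, and $B$ is large. The derivative of $\mu_{x,\xi}$ in $x$ has norm at most $C/B$. So $(\iota_xf)(\xi,z)=f(\xi)\mu_{x,\xi}(z)$ defines a smooth equivariant family of isometries $\iota_x:\mathcal H\to\mathcal K=\mathcal H\otimes L^2(\Hy)$ with $\|d\iota\|\le C/B$. Take $B=m$, and put $\tilde A_s=\iota A_s\iota^*$ and $\zeta(x)=\iota_x1_x$. The curvature of $d+\tilde A_s$ and the form $(d+\tilde A_1)\zeta$ are both $O(1/m)$. As a representation of $\Pi$, $\mathcal K$ is a multiple of $\ell^2(\Pi)$.

Now trivialize $E=\Hy\times E_0$ by $D$, and fix an isometry $e\cN\to E_0$. Choose an orthonormal basis of $\mathcal K$ which $\Pi$ permutes freely. For one vector in each orbit, compose the isometry with a new circular element of $\End(E_0)$, and extend by equivariance. This gives an equivariant linear map $V$ from $\mathcal K$ to the module maps $e\cN'\to E_0$, of norm at most $2$. Any two isometries $e\cN\to E_0$ differ by a unitary over $\cN$. So on basis vectors $V$ is a free circular family composed with a single isometry. For orthonormal $\zeta_1,\dots,\zeta_p$ the matrix $(V(\zeta_i)^*V(\zeta_l))$ thus has a Marchenko--Pastur distribution, and is within $2\sqrt{p\delta}+p\delta$ of the identity.

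Define $\Theta(\zeta\zeta'^*)=V(\zeta)V(\zeta')^*$ on finite rank operators. Then $\Theta$ is equivariant, preserves adjoints, and $\tau\circ\Theta=\delta\Tr$. On operators of bounded rank and norm we have $\Theta(x)\Theta(x')=\Theta(xx')$, $\Theta(x)V(\zeta)=V(x\zeta)$ and $\|\Theta(x)\|=\|x\|$, all up to errors $O(\sqrt\delta)$. Choose $\delta$ small in terms of $m$. The connections
\[ D_s=D+\Theta(\tilde A_s) \]
then have curvature $O(1/m)$, and $\tau(D_s-D)=0$. The isometric part $v$ of $V(\zeta)$ is an equivariant embedding $\underline e\to E$ with $D_1v=O(1/m)$.

Put $p=vv^*$ and
\[ \hat D=D_1-(D_1v)v^*+v(D_1v)^*(1-p). \]
This connection is within $O(1/m)$ of $D_1$, and $\hat Dv=0$. On $(1-p)E$ it is the compression of $D_1$. Its curvature there is $(1-p)(F_{D_1}+D_1p\wedge D_1p)(1-p)=O(1/m)$. Subtract from $\hat D$ the form $(1-\delta)^{-1}\tau(\hat D-D)(1-p)$. This form is $O(1/m)$, and so is its derivative, because $d\tau(\hat D-D)$ is the trace of the curvature of $\hat D$. The resulting connection differs from $D$ by a traceless form, so its curvature is traceless. Apply Theorem 3.3 to it on $(1-p)E$. We obtain a flat connection on $E$ with $\underline e$ as a parallel summand, within $Cm^{-1/12}$ of $D_1$.

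For the chain of connections take $D_s$ at sufficiently close values of $s$, followed by this flat connection. It has the stated properties when $m$ is large. The derivatives of $\tilde A_s$ and $\zeta$ are bounded by homogeneity, and the derivative bounds follow from this and Theorem 3.3.
\end{proof}

We can now prove the closing lemma. Put $n'=\lfloor n-\sqrt n\rfloor$.

\begin{theorem} Let $\epsilon>0$. For all large $n$ there are a Connes embeddable tracial von Neumann algebra $Q$, a projection $q\in M_2(M)$ over $M=L(\Pi)*Q$ with $\Tr q\le1+\epsilon$, and a unital embedding
\[ \pi:L(G_n)\to qM_2(M)q \]
with the following property. Whenever $0\le l<l+m\le n'$ there is an isometry $W\in qM_{2,1}(M)$ such that
\[ \|\pi(a_i^{(j)})W-Wa_i^{(j)}\|\le Cm\epsilon\qquad\text{for all $i$ and }l\le j<l+m. \]
\end{theorem}

\begin{proof} Let $\mathcal R$ be the hyperfinite $\mathrm{II}_1$-factor and $M_0=L(\Pi)*(\mathcal R\,\bar\otimes\,L(G_n))$. Write $g$ for the canonical unitaries of $L(\Pi)$ and $\lambda_g$ for those of $L(G_n)$. Let $\cN$ be generated by $\mathcal R$ and the $G_n$-conjugates of the elements $g\lambda_g^*$, $g\in\Pi$. Give $g$ and $\lambda_g$ degree $g\in G_n$, and give $\mathcal R$ trivial degree. By freeness, words of nontrivial total degree have trace zero. Hence $M_0=\cN\rtimes G_n$, with $G_n$ fixing $\mathcal R$. After a free extension $\cN$ is a factor. We will pass to further free extensions without changing notation. At the end,
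\[ M=\cN\rtimes G_n=L(\Pi)*Q,\qquad Q=(\mathcal R\,\bar\otimes\,L(G_n))*L(\mathbb F_\infty), \]
and $Q$ is embeddable by [22].

A flat $\Lambda$-bundle gives a unitary representation of $\Lambda$ on $E_x\otimes_{\cN}M$ for each $x$. The element $g$ acts by $g\otimes\lambda_g$ followed by parallel transport from $gx$ to $x$. This representation commutes with the right action of $M$, and every $g\ne1$ has trace zero in it. So it extends to an embedding of $L(\Lambda)$. Let $E_0$ be the $\Pi$-bundle $\Hy\times\cN$ with the trivial connection and the action $g(x,y)=(gx,gy\lambda_g^*)$. Its representation is the given copy of $L(\Pi)$ in $M$.

Fix a small $\epsilon'$, and let $\delta$ and $N$ be given by Lemma 4.1 for $\epsilon'$. Take orthogonal projections $e_j\in\mathcal R$ of trace $\delta(1-\delta)^j$, $j\ge0$. Applying the lemma repeatedly gives flat $\Pi$-bundles $E_j$ of rank $(1-\delta)^j$. On each $E_j$ we have a chain $D_{j,0},\dots,D_{j,N}$ from its flat connection to that of $E_{j+1}\oplus\underline{e_j}$.

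Lift the fibration to a smooth $\Pi$-invariant function $f:\Hy\to\mathbb R$ with $f\circ\sigma=f+1$ and $f(o)=0$. Its derivatives are bounded. Choose an integer $C_0$ so that $|f|\le C_0$ on the geodesics from $o$ to $\sigma o$ and to each $a_io$. Let $\rho(x)$ be the distance from $f(x)$ to $[-C_0,n'+C_0]$. Let $I_j$ be the open interval of heights at distance less than $(j+1)N$ from $[-C_0,n'+C_0]$.

We first spread the chains out along the infinite cyclic cover. Where $\rho=0$ take $E_0$ with its flat connection. Where $jN+i\le\rho\le jN+i+1$, with $0\le i<N$, take $E_j$ with the connection
\[ (1-\psi)D_{j,i}+\psi D_{j,i+1}. \]
Here $\psi$ is a fixed smooth function of $\rho-jN-i$, which rises from $0$ to $1$ and is constant near both ends. With $Z=D_{j,i+1}-D_{j,i}$, the curvature is a convex combination of the two curvatures plus $d\psi\wedge Z-\psi(1-\psi)Z\wedge Z$. It is traceless and has norm at most $C\epsilon'$. Call this object the \emph{sheet}. It is a bundle except at the endpoints of the intervals $I_j$, where it sheds the parallel summand $\underline{e_j}$.

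Now we wind it around $Y_n$. For $k\in\mathbb Z$ let the $k$-th sheet be the translate of the sheet by $\sigma^{kn}$. Let $m_j$ be the least integer with $m_jn>|I_j|$, and take $m_j$ copies of $\underline{e_j}$, labelled by $(j,c)$ with $c\in\mathbb Z/m_j$. Say that the $k$-th sheet \emph{occupies} the copy $(j,k\bmod m_j)$ at $x$ if $f(x)-kn\in I_j$. By the choice of $m_j$, no copy is occupied by two sheets at once. The rank of a sheet at $x$ is the total rank of the copies it occupies.

Let $\tilde E$ be the weakly closed direct sum of all the sheets and all the unoccupied copies. Where $f-kn$ crosses an endpoint of $I_j$, glue the summand shed by the $k$-th sheet to the copy $(j,k\bmod m_j)$. These crossings occur at integer heights. Near such heights all the connections are flat and the gluing maps are parallel. Between consecutive integer heights, $\tilde E$ is a direct sum of flat bundles whose connections are changed by forms with uniformly bounded derivatives. So $\tilde E$ is a smooth bundle with a connection $\tilde D$, whose curvature is traceless and of norm at most $C\epsilon'$. The group $\Pi$ acts on each summand, and $\sigma^n$ acts by $k\mapsto k+1$, $c\mapsto c+1$. Thus $\tilde E$ is a $G_n$-bundle. Its rank is
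\[ \sum_jm_j\,\delta(1-\delta)^j. \]
For each $j$ we have $m_j=1$ when $n$ is large, and always $m_j\le2+2C_0+2(j+1)N$. So the rank tends to $1$ as $n\to\infty$.

If $\epsilon'$ was chosen small enough, Theorem 3.3 gives a flat connection on $\tilde E$ within $\epsilon$ of $\tilde D$. Let $\pi$ be its representation at $o$, with the fiber written as $q\cN^2$. Over $\{\rho=0\}$ the original flat bundle $E_0$ is a $\Pi$-invariant and $\tilde D$-parallel summand of $\tilde E$. Put $x=\sigma^lo$ and $g=a_i^{(j)}$, with $l\le j<l+m$. The path from $x$ to $gx$ through $\sigma^jo$ and $g\sigma^jo=\sigma^ja_io$, made of translates of the chosen geodesics, stays in $\{\rho=0\}$ and has length at most $Cm$. Along it the two parallel transports differ by at most $Cm\epsilon$. We may therefore take for $W$ the inclusion of $E_0$ at $x$, followed by flat transport from $x$ to $o$.
\end{proof}

\section{The entropy of cyclic covers}

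\begin{theorem} Let $Y$ be a closed oriented hyperbolic $3$-manifold which fibers over the circle, and let $Y_n$ be its $n$-fold cyclic cover. Then
\[ \lim_{n\to\infty}\frac{h(L(\pi_1Y_n))}{\vol(Y_n)}=\frac1{6\pi}. \]
\end{theorem}

\begin{proof} By Corollary 2.3 it suffices to show that $\liminf h(L(G_n))/n\ge\vv$. Fix a small $\epsilon>0$ and $m\in\mathbb N$, and let $\epsilon'<1$ be small compared with $\epsilon/m$. For large $n$ apply Theorem 4.2 with $\epsilon'$. Divide $\{0,\dots,n'-1\}$ into at most $n/m+1$ blocks of length at most $m$, and let $W_l$ be the isometry for the $l$-th block.

Let $\xi$ be a good $k\times k$ microstate for $a^{[n']}$. Since $M=L(\Pi)*Q$ with $Q$ embeddable, Voiculescu's asymptotic freeness theorem [22] extends $\xi$ to a microstate for any prescribed finite subset of $M$. Apply this to the entries of $q$, $\pi(a^{[n]})$, $\pi(\sigma^n)$ and the $W_l$. Then correct the resulting matrices to a projection, unitaries and isometries. With $k'=\lfloor k\Tr q\rfloor$, we obtain a $k'\times k'$ microstate $\zeta$ for $(a^{[n]},\sigma^n)$, as good as we like. We also obtain isometries $w_l:\mathbb C^k\to\mathbb C^{k'}$ with
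\[ |w_l^*\zeta^{(j)}w_l-\xi^{(j)}|_2\le\epsilon/8\qquad\text{for $j$ in the $l$-th block.} \]

Cover the microstates $\zeta$ modulo conjugation at scale $\epsilon/C$. This has cost at most $(1+\epsilon')^2h(L(G_n))$, and the conjugating unitary can be absorbed into the $w_l$. Cover each $w_l$ in operator norm at scale $\epsilon/C$, at cost $C\log(C/\epsilon)$ [21]. These data confine $\xi$ to a set of diameter $\epsilon$ in the maximum metric. Hence
\[ \KK^{\max}_\epsilon(n')\le(1+\epsilon')^2h(L(G_n))+C(n/m+1)\log(C/\epsilon). \]
Divide by $n$. Let $n\to\infty$, then $\epsilon'\to0$, and then $m\to\infty$. This gives $\liminf h(L(G_n))/n\ge e(\epsilon)$. By Lemma 2.2, $e(\epsilon)\to\vv$ as $\epsilon\to0$.
\end{proof}

Recall that $h(M^t)=t^{-2}h(M)$ for every $\mathrm{II}_1$-factor $M$ [9, Proposition 1.3]. We thus have:

\begin{corollary} Let $Y$ and $Y'$ be as in Theorem 5.1 and let $\epsilon>0$. There is $n_0$ such that for all $n,m\ge n_0$ and $t>0$,
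\[ L(\pi_1Y_n)^t\cong L(\pi_1Y'_m)\quad\Longrightarrow\quad\Big|\,t^2\,\frac{\vol(Y'_m)}{\vol(Y_n)}-1\Big|<\epsilon. \]
In particular, if $L(\pi_1Y_n)\cong L(\pi_1Y'_n)$ for infinitely many $n$, then $\vol(Y)=\vol(Y')$. For large $n$ the factor $L(\pi_1Y_n)$ has finite positive $1$-bounded entropy and trivial fundamental group.
\end{corollary}

\begin{corollary} Every closed hyperbolic $3$-manifold $X$ has a tower of finite covers $X_i$ with $\bigcap_i\pi_1X_i=\{1\}$ and
\[ \lim_{i\to\infty}\frac{h(L(\pi_1X_i))}{\vol(X_i)}=\frac1{6\pi}. \]
\end{corollary}

\begin{proof} By [1], $X$ has an oriented fibered finite cover $X_0$, and all finite covers of $X_0$ fiber. Enumerate the nontrivial elements of $\pi_1X$. Given $X_{i-1}$, residual finiteness gives a finite cover of it whose group omits the first $i$ of them. Let $X_i$ be a cyclic cover of that manifold for which the ratio in Theorem 5.1 is within $1/i$ of its limit.
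\end{proof}

\begin{remark} {\rm The equality $h(L(\pi_1X))=\vol(X)/6\pi$ for every closed hyperbolic $3$-manifold would follow from Corollary 5.3 together with the index formula $h(L(G'))=[G:G']\,h(L(G))$ for these groups. Conversely it implies that formula. We have not proved the index formula. The covering estimates of Section 2 and the closing lemma both lose an amount of entropy which we only know to be $o(n)$.}
\end{remark}

\end{document}
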